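\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools,enumitem,hyperref}
\setlist[enumerate]{label=\textit{(\roman*)},ref=(\roman*),align=left,leftmargin=*}
\newtheoremstyle{thm}{11pt}{11pt}{\itshape}{}{\scshape}{.}{ }{}
\swapnumbers
\theoremstyle{thm}
\newtheorem{thm}{- Theorem}[section]
\newtheorem{prop}[thm]{- Proposition}
\newtheorem{cor}[thm]{- Corollary}
\newtheorem{lemma}[thm]{- Lemma}
\newtheorem{dfn}[thm]{- Definition}
\newtheorem{oss}[thm]{- Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\co}{\mathsf{c}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\eqdef}{\coloneqq}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\slack}{\mathfrak{s}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
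\DeclareMathOperator{\epi}{epi}

\title{On the singularities of nonlocal minimal surfaces\\ in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $s\in(0,1)$ we construct a smooth, even, strictly positive function $a$ on the sphere such that the nonlocal perimeter in $\R^3$ with kernel $a(h/|h|)|h|^{-3-s}$ has a singular entire minimiser. Hence the known flatness of minimisers in the plane extends to no higher dimension, and the regularity theorem of Almgren, Schoen and Simon for anisotropic perimeters in $\R^3$ has no nonlocal counterpart.

In the first part of the paper we design a crystalline interaction for which a double pyramid is a minimiser with a linear margin.

In the second part we replace this interaction by a smooth positive kernel, and we prove that the singularity survives.
\end{abstract}

\tableofcontents

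\section{Introduction}
Roughly speaking, a minimising surface is smooth when the ambient space leaves too little room for a singularity to pay off. For smooth, uniformly elliptic anisotropic perimeters the amount of room that is needed is known exactly. Almgren, Schoen and Simon \cite{ASS} proved that minimisers in $\R^3$ are smooth, whatever the anisotropy, and Morgan \cite{Mor} found a singular one in $\R^4$.

The same question can be asked of \emph{nonlocal perimeters}. For an even kernel $K\geq0$ on $\R^d$, put $L_K(X,Y)\eqdef\int_X\int_YK(y-x)\de y\de x$ and
\[
\Per_K(E,\Omega)\eqdef L_K(E\cap\Omega,E^\co)+L_K(E\cap\Omega^\co,E^\co\cap\Omega),
\qquad \Per_K(E)\eqdef L_K(E,E^\co).
\]
Berendsen and Pagliari \cite{BP} showed that Plateau's problem for this functional is solvable for every measurable $K$, every bounded open $\Omega$ and every datum of finite energy. For radial, strictly decreasing kernels they also showed that flat data have flat solutions. We are concerned with the regularity of solutions for the best behaved anisotropic kernels, namely
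\begin{equation}\label{eq:K}
K(h)=\frac{a(h/|h|)}{|h|^{d+s}},\qquad s\in(0,1),\quad a\in C^\infty(\mathbb S^{d-1})\text{ even and strictly positive}.
\end{equation}
The choice $a=1$ gives the fractional perimeter of Caffarelli, Roquejoffre and Savin \cite{CRS}, and anisotropic versions were introduced by Ludwig \cite{Lud}.

\begin{dfn}
A measurable set $E\subset\R^d$ is an \emph{entire minimiser} of $\Per_K$ if, for every ball $\Omega$, $\Per_K(E,\Omega)$ is finite and $\Per_K(E,\Omega)\leq\Per_K(F,\Omega)$ whenever $F\setminus\Omega=E\setminus\Omega$.
\end{dfn}

In the plane, nontrivial entire minimisers are halfplanes. This is due to Savin and Valdinoci \cite{SV} when $a=1$, and to Cinti, Serra and Valdinoci \cite{CSV} for a class that contains all the kernels \eqref{eq:K}. In higher dimension, most of what is known concerns $a=1$. Minimisers are then smooth if $d\leq7$ and $s$ is close to $1$ \cite{CV}, or if $d=3$ and $s$ is close to $0$ \cite{Tsi}. Singular minimisers have been found only very recently. The Simons cone in $\R^8$ is one, by Novaga and Paolini \cite{NP} for $s$ close to $1$ and by del Pino and Wei \cite{dPW} for all $s$. For small $s$, Palatucci \cite{Pal} proved the minimality of one of the cones of \cite{DdPW} in $\R^7$. To our knowledge, no singular minimiser was known below dimension seven for any kernel \eqref{eq:K}.

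We prove that, for this class of kernels, \emph{the first singular dimension is three, for every $s\in(0,1)$}. Precisely, Theorem \ref{stm:main} provides a kernel \eqref{eq:K} in $\R^3$ and an entire minimiser of the form
\[
E=\{(x',z)\in\R^2\times\R: |z|>w(x')\},\qquad \tfrac12|x'|\leq w(x')\leq2|x'|.
\]
Its two sheets touch at the origin. By taking cylinders, we get singular sets of dimension at least $d-3$ in every $\R^d$ with $d\geq3$. The phenomenon is purely nonlocal: the local perimeter with surface tension $\nu\mapsto\int_{\mathbb S^2}a(\theta)|\theta\cdot\nu|\de\theta$, which is the one associated with $K$, falls under \cite{ASS}.

In Section \ref{sec:cryst} we allow $a$ to be a measure. We put atoms on directions that are parallel to two facets of a pyramid, so that the facets become rigid. We then add directions that make the pyramid and its opposite attract each other. The resulting double pyramid is a minimiser, and every one-sided variation costs at least a multiple of its weighted volume. Fitting the energy to the surface is the method of \cite{Mor} and of Mooney and Yang \cite{MY} in the local setting. Our proof uses slicing by lines, as in \cite{Lud}, and a one-dimensional form of the nonlocal calibrations of Cabr\'e \cite{Cab} and Pagliari \cite{Pag}. The treatment of facets parallels calibrability for crystalline perimeters \cite{BNP}.

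Section \ref{sec:smooth} is devoted to smoothing the kernel. Compactness alone does not suffice here, because a perturbed minimiser could open a tiny neck or a tiny gap at the vertex. We first construct a stationary set that is close to the double pyramid \emph{at all scales}, by a fixed point argument and an energy estimate of Saint-Venant type (compare \cite{Tou}). We then show that the smoothed atoms yield a Hardy inequality with a large constant, and we deduce minimality.

We close the introduction with some notation. Points of $\R^3$ are written $x=(x',z)$, and functions of $x'$ are also regarded as functions of $x$. We put $\epi w\eqdef\{z>w(x')\}$ and $B_R\eqdef B(0,R)$. Sets and functions are measurable, and we disregard null sets. A \emph{one-sided variation} of $E$ is a bounded set $A$ contained either in $E^\co$ or in $E$, and its cost is
\[
D(E;A)\eqdef\begin{cases}\Per_K(A)-2L_K(A,E)&\text{if }A\subset E^\co,\\ \Per_K(A)-2L_K(A,E^\co)&\text{if }A\subset E.\end{cases}
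\]
If $E$ has locally finite $K$-perimeter, this equals $\Per_K(E\triangle A,\Omega)-\Per_K(E,\Omega)$ for any ball $\Omega\supset A$. The exponent $s$ is fixed, and the main parameters are chosen in the order
\[
k,\quad n,\quad M,\quad \varsigma,\quad \omega,\quad \mu,\quad \delta,\quad \lambda,\quad \eps .
\]
The first three are large and the others are small. Positive constants $c$, $C$ may depend on the parameters that have already been fixed, whereas $c_s$, $C_s$ depend on $s$ only.

\section{A crystalline nonlocal perimeter}\label{sec:cryst}
\subsection{The nonlocal perimeter associated with a measure on directions}
Let $\sigma$ be a finite positive measure on $\{\theta\in\R^3:1\leq|\theta|\leq2\}$. We set
\[
L_\sigma(X,Y)\eqdef\frac s2\iint\frac{|X\cap(Y-t\theta)|}{|t|^{1+s}}\de t\de\sigma(\theta),
\]
and we define $\Per_\sigma$ and $D_\sigma$ accordingly. If $\sigma$ has a smooth density $\bar\sigma$ on the plane $\{\theta=(\theta',1)\}$, then $L_\sigma=L_K$ with
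\begin{equation}\label{eq:density}
K(h)=\tfrac s2\,\bar\sigma(h'/h_3)\,|h_3|^{-3-s},
\end{equation}
which is smooth away from $0$. The surface measure of $\mathbb S^2$ gives a multiple of $|h|^{-3-s}$.

\begin{lemma}\label{stm:basic}
Consider measures of uniformly bounded mass, all of which dominate a fixed nonzero measure with smooth density on the plane $\{\theta_3=1\}$.
\begin{enumerate}
\item\label{it:lim} Let $\sigma_j\rightharpoonup\sigma$, let $X_j\to X$ in $L^1$ within a fixed ball, and let $Y_j\to Y$ in $L^1_{\rm loc}$. Then $\Per_\sigma(X)\leq\liminf\Per_{\sigma_j}(X_j)$. If $|X_j\cap(Y_j+h)|\leq C|h|$ for all $h$, then $L_{\sigma_j}(X_j,Y_j)\to L_\sigma(X,Y)$.
\item\label{it:comp} Subsets $X_j$ of a fixed ball with $\Per_{\sigma_j}(X_j)\leq C$ are precompact in $L^1$.
\item\label{it:dens} Given $\Lambda\geq0$, there is $c>0$ with the following property. Suppose that $r\leq1$ and that
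\[\Per_\sigma(F\cap B)\leq2L_\sigma(F\cap B,B^\co)+\Lambda|F\cap B|\quad\text{for all }B=B(x,\rho),\ \rho\leq r.\]
If $|F\cap B(x,r)|\leq cr^3$, then $|F\cap B(x,r/2)|=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The measures of the intersections converge locally uniformly in $(t,\theta)$. Thus \ref{it:lim} follows from Fatou's Lemma and dominated convergence.

The map $\theta\mapsto\int|X\triangle(X+t\theta)||t|^{-1-s}\de t$ is even, $s$-homogeneous and subadditive, so it is controlled by its values on any basis. Averaging over bases, we see that $\Per_\sigma$ dominates a fixed multiple of the fractional perimeter. This gives \ref{it:comp}, as well as $\Per_\sigma(X)\geq c|X|^{1-s/3}$.

For \ref{it:dens} we argue as in \cite[Section 4]{CRS}. The function $V(\rho)=|F\cap B(x,\rho)|$ satisfies $V(\rho)^{1-s/3}\leq C\int_0^\rho(\rho-t)^{-s}V'(t)\de t$, whence $\int_0^\rho V^{1-s/3}\leq C\rho^{1-s}V(\rho)$. The numbers $v_j=r^{-3}V(r/2+2^{-j-1}r)$ therefore obey $v_{j+1}^{1-s/3}\leq C2^jv_j$, and they tend to $0$ if $v_0$ is small.
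\end{proof}

By Fubini's Theorem, $D_\sigma(E;A)$ is an integral of one-dimensional costs over the lines $t\mapsto x+t\theta$. Lengths on such a line are always measured in the parameter $t$. The perimeter of a bounded $Z\subset\R$ is
\[
\p(Z)\eqdef\frac s2\int_Z\int_{Z^\co}\frac{\de t\de t'}{|t-t'|^{1+s}}\geq\varpi(|Z|),\qquad \varpi(l)\eqdef\frac{l^{1-s}}{1-s}.
\]
The inequality follows by rearrangement, and it is an equality for intervals. In particular, enlarging an interval has nonnegative cost. So has every one-sided variation of a half-line, because $Z$ interacts equally with the parts of $Z^\co$ on the left and on the right of its points.

We call $g\geq0$ a \emph{calibrating density} on a bounded interval $J$ if
\[
\int_Jg=\varpi(|J|)\qquad\text{and}\qquad\slack(Z)\eqdef\varpi(|Z|)-\int_Zg\geq0\quad\text{for all }Z\subset J.
\]
These densities form a convex set. It contains a constant, and the power $-s$ of the distance from either endpoint.

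\begin{lemma}\label{stm:line}
Let $v\colon\R\to\R$ be concave and tend to $-\infty$ at both ends. Let $J$ be its set of maximum points, possibly a singleton. Extend a calibrating density $g$ on $J$ by setting $g(t)=|\{v>v(t)\}|^{-s}$ outside $J$. Then, for every superlevel $I=\{v>\kappa\}$ and every bounded $Z$,
\begin{align*}
\p(I\cup Z)-\p(I)&\geq\textstyle\int_Zg+\slack(Z\cap J)&&\text{if }Z\cap I=\emptyset,\\
\p(I\setminus Z)-\p(I)&\geq-\textstyle\int_Zg+\slack(J\setminus Z)&&\text{if }Z\subset I.
\end{align*}
\end{lemma}
\begin{proof}
The map $t\mapsto|\{v>v(t)\}|$ sends Lebesgue measure on $J^\co$ to Lebesgue measure on $(|J|,\infty)$. Hence $\int_Ig=\p(I)$. By the same fact and the concavity of $\varpi$, any bounded $Y$ satisfies
\[\int_{Y\setminus J}g\leq\varpi(|J|+|Y\setminus J|)-\varpi(|J|)\leq\varpi(|Y|)-\varpi(|Y\cap J|).\]
Therefore $\p(Y)\geq\int_Yg+\slack(Y\cap J)$. Take $Y=I\cup Z$ or $Y=I\setminus Z$.
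\end{proof}

\subsection{The pyramid and its facets}
Let $k$ and $n/k$ be large, with $n$ even, and let $\alpha\eqdef2\pi/n$. Indices are taken modulo $n$ and are represented in $(-n/2,n/2]$. Put $\nu_i\eqdef(\cos i\alpha,\sin i\alpha)$ and
\begin{gather*}
N(x')\eqdef\max_i\nu_i\cdot x',\qquad \ell_i(x)\eqdef z-\nu_i\cdot x',\qquad u\eqdef z-N=\min_i\ell_i,\\
P\eqdef\{u>0\},\qquad E_0\eqdef P\cup(-P).
\end{gather*}
Let $S_i\eqdef\{N=\nu_i\cdot x'\}\subset\R^2$, and let $\Sigma$ be the union of the boundaries of these sectors. \emph{Symmetric} will mean invariant under the dihedral group of the polygon $\{N<1\}$. On $S_0$ we write $x'=N\cdot(1,\xi\tan\frac\alpha2)$ with $|\xi|\leq1$, and we transfer the coordinate $\xi$ to the other sectors by rotation.

The directions that will hold the facets are
\[
\theta_m\eqdef\Big(\frac{\nu_m}{\cos k\alpha},1\Big),\qquad\sigma_f\eqdef\sum_m\delta_{\theta_m},\qquad\tau\eqdef\frac1{\cos k\alpha}-1 .
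\]
Notice that $\ell_i(\theta_m)\geq-\tau$, and that $\ell_i(\theta_m)$ has the sign of $|i-m|-k$. Consider a line of direction $\theta_m$ that misses the vertical axis. Its projection crosses exactly one of the sectors $S_{m\pm k}$, along a segment $J$ that we call a \emph{chord of the family $m$}. On the line, $u$ is concave, it tends to $-\infty$, and it is maximal exactly above $J$. On a chord of the family $k$ in $S_0$ we have, for a constant $p>0$,
\begin{equation}\label{eq:chord}
N=\frac p{1-\gamma\xi},\qquad\de t=\frac{p\gamma\de\xi}{(1-\gamma\xi)^2},\qquad\text{where }\gamma\eqdef\frac{\tan(\alpha/2)}{\tan k\alpha}\sim\frac1{2k}.
\end{equation}
Finally, let $\rho_m(x')\eqdef|\{t:u(x+t\theta_m)\geq u(x)\}|$, which does not depend on $z$.

The next result says that the pyramid has a whole interval of generalised curvatures.

\begin{prop}[Calibration of the facets]\label{stm:facet}
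There is $c_*>0$, depending only on $s$, such that the following holds if $k$ and $n/k$ are large. Put $\eta\eqdef k^{s-2}$. There is $H_0>0$ such that, for each $H\in[H_0-\eta,H_0+\eta]$, one can find functions $g_m$ on $\R^2$ with these properties:
\begin{enumerate}
\item $\sum_mg_m=HN^{-s}$, and $g_m=\rho_m^{-s}$ outside $S_{m\pm k}$;
\item on each chord $J$ of the family $m$, $g_m$ is a calibrating density and
\begin{equation}\label{eq:strict}
\slack(Z)\geq c_*|J|^{-s}\min\{|Z|,|J\setminus Z|\}.
\end{equation}
\end{enumerate}
Moreover, $\rho_m\geq c_sN/k$ and $H_0\leq C_sk^sn$.
\end{prop}
\begin{proof}
We work at the points $x=(1,\xi\tan\frac\alpha2,1)$ and we write $\rho_m(\xi)$. Since $\rho_{-m}(\xi)=\rho_m(-\xi)$, the function $T\eqdef\sum_{m\neq\pm k}\rho_m^{-s}$ is even. We claim that, uniformly in $\xi$ as $k$ and $n/k$ diverge,
\begin{equation}\label{eq:T}
\frac{T(\xi)-T(0)}{2k^s}\to T_*(\xi)\eqdef\sum_{j\geq1}\big[(2j-\xi)^{-s}+(2j+\xi)^{-s}-2(2j)^{-s}\big].
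\end{equation}
Let $m=k+j\in[0,n/2]$ with $j\neq0$, and write $\theta_m=(\theta^1,\theta^2,1)$. For $i\neq0$ put $y_i\eqdef\tan\frac\alpha2\cot\frac{i\alpha}2$. The half-angle formulas give
\[
\frac{\ell_i(x+t\theta_m)}{1-\cos i\alpha}=1-\xi y_i+tq_m(y_i),\qquad q_m(y)\eqdef a_my^2-b_my+\frac{1+\theta^1}2,
\]
where $a_m=(1-\theta^1)/(2\tan^2\frac\alpha2)$ and $b_m=\theta^2/\tan\frac\alpha2$. Thus $|a_m|$ is comparable to $|m^2-k^2|$ and $|b_m|\leq Cm$, with absolute constants. The constraint $\ell_0\geq0$ reads $ta_m\geq0$. It implies $\ell_{\pm1}\geq0$, because $\ell_{\pm1}(\theta_m)\ell_0(\theta_m)\geq0$. Hence
\begin{equation}\label{eq:rho}
\frac1{\rho_m(\xi)}=\max_{|i|\geq2}\frac{-\sgn(a_m)\,q_m(y_i)}{1-\xi y_i},\qquad\text{with }|y_i|\leq\frac12 .
\end{equation}

For fixed $j$, we have $q_m(y)/k\to2jy^2-2y$, and the set of the $y_i$ converges to $\{1/i\}\cup\{0\}$. For integer $i$,
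\[i(i-\xi)-2(2j-\xi)(i-j)=(i-2j)^2+\xi(i-2j)\geq0,\]
with equality at $i=2j$. So \eqref{eq:rho} shows that $k\rho_m(\xi)\to|2j-\xi|$ uniformly.

Let now $|j|$ be large. The maximum of $-\sgn(a_m)q_m$ on $\R$ is $\tan^2k\alpha/(4|a_m|\tan^2\frac\alpha2)$. Therefore, for any $j\neq0$,
\[\rho_m\geq c|a_m|k^{-2}\geq c|j|/k,\qquad|a_m|\rho_m\geq cj^2.\]
At $t=\sgn(a_m)\rho_m$, the convex parabola $1-\xi y+tq_m(y)$ is nonnegative at all the $y_i$, and it vanishes at a $y_i$ that realises \eqref{eq:rho}. This $y_i$ is then the nearest one to the vertex of the parabola. The vertex is $v_m+O(j^{-2})$, where $v_m\eqdef b_m/(2a_m)=O(1/|j|)$. The spacing of the $y_i$ near a point $y$ is $O(y^2+\alpha^2)$, so $y_i=v_m+O(j^{-2})$. It follows that $(\log\rho_m)'=-y_i/(1-\xi y_i)=-v_m+O(j^{-2})$ for a.e.\ $\xi$, and that
\[\rho_m(\xi)^{-s}+\rho_m(-\xi)^{-s}-2\rho_m(0)^{-s}=O(k^s|j|^{-2-s}).\]
This proves \eqref{eq:T}.

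Let $G_*\eqdef\text{const}-T_*$ be normalised by $\int_0^1G_*=1/(1-s)$. It is even, and it decreases on $[0,1]$. On $(0,1)$,
\[(\xi^{-s}-G_*)'=-s\sum_{j\geq0}\big[(2j+\xi)^{-1-s}-(2j+2-\xi)^{-1-s}\big]<0.\]
Hence $y\mapsto\int_0^y(\xi^{-s}-G_*)\de\xi$ is strictly concave and vanishes at $0$ and $1$, so it is at least $c_s\min\{y,1-y\}$. This means that $2^{-s}G_*$ is a calibrating density on $(-1,1)$ and that it satisfies an estimate of the form \eqref{eq:strict}. A perturbation with zero integral changes $\slack(Z)$ by at most its supremum norm times $\min\{|Z|,|J\setminus Z|\}$. Thus, for a suitable $c_*$,
\begin{equation}\label{eq:open}
\begin{gathered}
\text{every function with integral $\varpi(2)$ that is uniformly close}\\
\text{to $2^{-s}G_*$ satisfies \eqref{eq:strict} on $(-1,1)$.}
\end{gathered}
\end{equation}

On $S_0$ we now define $g_{\pm k}\eqdef N^{-s}\big(\frac12(H-T(\xi))\pm\beta\xi\big)$, so that $\sum_mg_m=HN^{-s}$. We choose $H_0$ so that $\int_Jg_k=\varpi(|J|)$ when $H=H_0$ and $\beta=0$. By \eqref{eq:chord}, this identity is preserved for other values of $H$ if
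\[
\beta\int_{-1}^1\xi(1-\gamma\xi)^{s-2}\de\xi=-\frac{H-H_0}2\int_{-1}^1(1-\gamma\xi)^{s-2}\de\xi,
\]
which gives $|\beta|\leq C_sk\eta=o(k^s)$. Rescale $J$ to $(-1,1)$ and multiply $g_k$ by $(|J|/2)^s$. By \eqref{eq:T} and the normalisation, the result converges uniformly to $2^{-s}G_*$, and \eqref{eq:open} applies. The last two bounds in the statement follow from $\rho_m\geq c|j|/k$ and \eqref{eq:chord}.
\end{proof}

Letting $J\setminus Z$ shrink to a point in \eqref{eq:strict}, we find
\begin{equation}\label{eq:lower}
g_m\geq(1+c_*)|J|^{-s}\ \text{ on the chords},\qquad\text{hence }g_m\geq\rho_m^{-s}\text{ everywhere}.
\end{equation}
For outer variations we need some extra weight near the edges. Take $H=H_0+\eta$. On each chord $(t_1,t_2)$, mix $g_m$ with a small proportion of the calibrating density $\frac12((t-t_1)^{-s}+(t_2-t)^{-s})$. Chords are transversal to $\Sigma$, so we obtain densities $g_m^+$ that satisfy \eqref{eq:strict} with $c_*/2$ and, for some $c_1>0$,
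\begin{equation}\label{eq:g+}
\sum_mg_m^+\geq\Big(H_0+\frac\eta2\Big)N^{-s}+2c_1\dist(x',\Sigma)^{-s}.
\end{equation}
From now on $k$ is fixed. It depends only on $s$, and one more lower bound on it will appear in Lemma \ref{stm:SV}.

\subsection{Minimality of the double pyramid}
Inside $P$ we must improve the weight $N^{-s}$ to $z^{-s}$. This is where we choose $n$.

\begin{lemma}\label{stm:inner}
If $n$ is large, then $D_{\sigma_f}(P;A)\geq-(H_0-\eta/2)\int_Az^{-s}$ for every bounded $A\subset P$.
\end{lemma}
\begin{proof}
Let $H=H_0-\eta$ and $\Lambda\geq1$. On the lines of direction $\theta_m$ we apply Lemma \ref{stm:line} to $v=\min\{u,\Lambda\tau z\}$, whose positivity set is $P$. If the maximum set of $v$ is not a point, it lies above part of a chord. On it we use $g_m$ if it covers the whole chord, and the constant density otherwise. Call $G_m^\Lambda$ the resulting function on $P$. It suffices to show that an average in $\Lambda$ of $\sum_mG^\Lambda_m$ is at most $(H_0-\eta/2)z^{-s}$.

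Fix $x\in P$ above $S_0$ and put $y\eqdef u(x)/(\Lambda\tau z)$. If $|m|>k$, the interval $\{t:u(x+t\theta_m)\geq u(x)\}$ is $[0,\rho_m]$, and we set $\rho_m^+\eqdef\rho_m$. If $|m|\leq k$, we set $\rho_m^+\eqdef0$. In this case $\rho_m\leq N\leq z$, and hence $g_m\geq z^{-s}$.

Suppose that $y>1$. The slope of $u$ along the line is at least $-\tau$, and therefore
\begin{equation}\label{eq:deep}
G_m^\Lambda(x)\leq\big(\rho_m^++(y-1)\Lambda z\big)^{-s}.
\end{equation}
Suppose instead that $y<1$. Then $\{v\geq v(x)\}$ is the part of $\{u\geq u(x)\}$ above height $yz$. If nothing is cut off, as is the case when $|m|>k$, then $G_m^\Lambda=g_m$. Otherwise the remaining length is at least $(1-y)z$. This gives $G_m^\Lambda\leq((1-y)z)^{-s}$ for $|m|<k$. For $|m|=k$ the bound has an extra factor $1/(1-s)$, but a cut can only occur if $y>1/2$. In all cases,
\[
\sum_mG_m^\Lambda(x)\leq HN^{-s}+C_sk\,y|1-y|^{-s}\chi_{\{y<2\}}\,z^{-s}.
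\]
We average over $[1,\Lambda_1]$ with respect to $\mathrm{d}\Lambda/(\Lambda\log\Lambda_1)$. For a large $\Lambda_1$, independent of $n$, the last term contributes at most $\frac\eta4z^{-s}$.

At $\xi=0$ and $N=1$ we have $\rho_m\leq(1-\cos m\alpha)/\tau$ for $|m|>k$. By \eqref{eq:lower} and Jensen's inequality,
\[\liminf_{n\to\infty}\frac H{n\tau^s}\geq\frac1{2\pi}\int_0^{2\pi}(1-\cos t)^{-s}\de t>1.\]
So there is $\vartheta>0$ such that $H\geq n\tau^s(1-\vartheta)^{-s}$ for all large $n$. Let $\Lambda_2\eqdef(\Lambda_1+1)/\vartheta$.

If $u(x)\leq\Lambda_2\tau z$, then $N\geq(1-\Lambda_2\tau)z$. Since $H\tau=O(1/n)$, we get $HN^{-s}\leq(H+\eta/4)z^{-s}$ for large $n$, which is enough.

If $u(x)>\Lambda_2\tau z$, then \eqref{eq:deep} gives $G_m^\Lambda\leq(\rho_m+(1-\vartheta)u/\tau)^{-s}$ for all $m$ and all $\Lambda\leq\Lambda_1$. By the reverse Minkowski inequality and \eqref{eq:lower},
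\[
\Big(\sum_mG_m^\Lambda\Big)^{-1/s}\geq H^{-1/s}N+n^{-1/s}(1-\vartheta)\frac u\tau\geq H^{-1/s}(N+u)=H^{-1/s}z.\qedhere
\]
\end{proof}

We now fix $n$ and introduce the attraction. A line whose direction $\theta$ lies in $P$ meets $E_0$ in the complement of a bounded interval, which we call its \emph{gap}. We denote by $I(x,\theta)$ the gap of the line through $x$.

\begin{thm}[Sharp minimality]\label{stm:cryst}
There is a symmetric measure $\sigma_a$, with a smooth density compactly supported in $P\cap\{z=1\}$, such that $\sigma_0\eqdef\sigma_f+\sigma_a$ satisfies
\begin{equation}\label{eq:sharp}
D_{\sigma_0}(E_0;A)\geq c\int_A|x|^{-s}\de x\qquad\text{for every one-sided variation }A.
\end{equation}
Moreover, the function $f_0(x')\eqdef\int|I((x',N(x')),\theta)|^{-s}\de\sigma_a(\theta)$ satisfies $f_0\leq CN^{-s}$ and
\begin{equation}\label{eq:f0}
\Big(H_0-\frac\eta8\Big)N^{-s}\leq f_0\leq\Big(H_0+\frac\eta8\Big)N^{-s}+c_1\dist(x',\Sigma)^{-s}.
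\end{equation}
\end{thm}
\begin{proof}
We take $\sigma_a=\sigma_v+\sum_i\sigma_i$, where all the summands have smooth densities.

The measure $\sigma_v$ is radial, it has mass $2^sH_0$, and it is concentrated near $(0,0,1)$. Let $r(x,\theta)$ be twice the distance from $x$ to the midpoint of $I(x,\theta)$. In the vertical direction $r=2|z|$. We can thus take the support of $\sigma_v$ so small that
\begin{equation}\label{eq:vert}
\Big|\int r(x,\theta)^{-s}\de\sigma_v-H_0|z|^{-s}\Big|\leq\frac\eta8|z|^{-s}\qquad\text{on }\overline{E_0}\setminus\{0\}.
\end{equation}

The measure $\sigma_i$ has mass $M$ and it is supported where $\varsigma<\ell_i,\ell_{i+1}<2\varsigma$. Let $\theta$ belong to its support and let $x\notin E_0$. To enter $P$ or $-P$, the forms $\ell_i$ and $\ell_{i+1}$ must become both positive or both negative. Hence
\begin{equation}\label{eq:gap}
|I(x,\theta)|\geq\frac{\max\{|\ell_i(x)|,|\ell_{i+1}(x)|\}}{2\varsigma}\geq\frac c\varsigma\dist(x,\mathscr E)\geq\frac c\varsigma\dist(x',\Sigma),
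\end{equation}
where $\mathscr E$ is the union of the edges of $E_0$. So \eqref{eq:f0} holds if $M\varsigma^s$ is small. The bound $f_0\leq CN^{-s}$ is clear.

\emph{Inner variations.} Let $A\subset E_0$. A line of direction $\theta_m$ meets at most one of $\pm P$, so Lemma \ref{stm:inner} applies to each of them. Removing $A$ enlarges the gaps. Thus the $\sigma_i$ give a nonnegative cost. By Lemma \ref{stm:line} and \eqref{eq:vert}, $\sigma_v$ gives at least $(H_0-\eta/8)\int_A|z|^{-s}$. This proves \eqref{eq:sharp}.

\emph{Outer variations.} Let $A\subset E_0^\co$. We bound the cost due to each part of $\sigma_0$ from below by the integral over $A$ of a function, which we call its contribution. Until the last step, constants do not depend on $M$ and $\varsigma$. Put $W\eqdef\{(1-\delta_1)N<|z|<N\}$, with $\delta_1$ small.

For $\sigma_v$ we apply Lemma \ref{stm:line} to each gap, with a function $v$ that is even about the midpoint and maximal on the middle half. We use the constant density there. The contribution is at least $-C|x|^{-s}$ everywhere. By \eqref{eq:vert} and continuity, it is at least $-(H_0+\eta/4)N^{-s}$ in $W$.

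We turn to $\sigma_f$. If $(1-\delta_1)(1+\tau)>1$, a line of direction $\theta_m$ meets at most one of the two components of $\{|z|>(1-\delta_1)N\}$. On the lines that meet the upper one we use $v=u$ and $g_m^+$, and we proceed symmetrically for the lower one. The contribution is nonnegative, and in $W$ it is at least the right-hand side of \eqref{eq:g+}.

On the remaining lines we may use
\begin{equation}\label{eq:spike}
\p(Z)\geq\varpi(|Z|)\geq\int_Z|2(t-t_0)|^{-s}\de t\qquad\text{for any }t_0,
\end{equation}
or an average of such bounds. Let $\mathscr R$ be the set of the points outside $\overline{E_0}$ at which two of the $\ell_i$ vanish. It is a finite union of rays. At any $x_0\notin\overline{E_0}$, the indices with $\ell_i>0$ and those with $\ell_i<0$ form two nonempty arcs, separated on each side by at most one zero. Moving $2k$ steps outwards from an end of the shorter arc, we find $m$ with $\ell_{m-k}(x_0)\ell_{m+k}(x_0)<0$. These two forms vanish on $\theta_m$. Hence $\theta_m$ is not parallel to $x_0$ and, if $\delta_1$ is small, the lines of direction $\theta_m$ that pass near $x_0$ miss $W\cup E_0$. We apply this to each ray of $\mathscr R$, and we take for $t_0$ the point of the line nearest to $\R x_0$. Averaging over the finitely many rays, we get a contribution of at least $c\dist(x,\mathscr R)^{-s}$ in an open conical neighbourhood $W'$ of $\mathscr R$. We shrink $W'$ so that the contributions of $\sigma_f$ and $\sigma_v$ add up to at least $|x|^{-s}$ there.

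Lastly, we consider the $\sigma_i$. For an interval $I$ and $\vartheta\in(0,1/4)$, let $I_\vartheta$ be obtained by removing a length $\vartheta|I|$ at both ends. We claim that
\begin{equation}\label{eq:hole}
\p(I\setminus Z)-\p(I)\geq\varpi(|Z\cap I_\vartheta|)-C_\vartheta|I|^{-s}|Z|\qquad\text{for }Z\subset I.
\end{equation}
Indeed, let $J=I_{\vartheta'}$ with $\vartheta'\in(0,\vartheta)$. By submodularity, the left-hand side is at least
\[\big[\p(I\setminus(Z\setminus J))-\p(I)\big]+\big[\p(J\setminus Z)-\p(J)\big].\]
The first bracket is at least $-|I|^{-s}|Z|/(1-s)$. The second is at least $\p(Z\cap J)-2\int_{Z\cap J}\dist(t,\partial J)^{-s}\de t$. Averaging in $\vartheta'$ gives \eqref{eq:hole}.

Let $x\neq0$ belong to the closed cone $W''\eqdef\{|z|\leq(1-\delta_1)N\}\setminus W'$. At most one $\ell_i$ vanishes at $x$. By compactness, there is then an index $i$ with $\ell_i(x)\ell_{i+1}(x)\leq-c|x|^2$. For $\theta$ in the support of $\sigma_i$, both ends of the gap are at a distance comparable to $|x|/\varsigma$ from $x$. Thus $x\in I(x,\theta)_\vartheta$, with $\vartheta$ independent of $M$ and $\varsigma$. We combine \eqref{eq:hole}, \eqref{eq:gap} and \eqref{eq:spike}, with $t_0$ the point nearest to the origin. It follows that $\sum_i\sigma_i$ contributes at least
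\[cM|x|^{-s}\chi_{W''}-CM\varsigma^s\dist(x,\mathscr E)^{-s}.\]
We choose $M$ so large that the first term prevails over the contribution of $\sigma_v$ in $W''$. Then we choose $\varsigma$ small. In $W$ the second term is absorbed by the last summand of \eqref{eq:g+}, and elsewhere in $E_0^\co$ it is a small multiple of $|x|^{-s}$. The total contribution is at least $c|x|^{-s}$.
\end{proof}

\section{Singular minimisers for smooth kernels}\label{sec:smooth}
Our main result is the following.

\begin{thm}\label{stm:main}
For every $s\in(0,1)$ there exist a kernel $K$ of the form \eqref{eq:K} in $\R^3$ and a function $w$, with $\frac12|x'|\leq w(x')\leq2|x'|$, such that $E=\{|z|>w(x')\}$ is an entire minimiser of $\Per_K$. In every ball, $E$ is the only solution of Plateau's problem with its own exterior datum. The origin belongs to $\partial E$, and no blow-up of $E$ there is a halfspace.
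\end{thm}

\begin{cor}
For every $d\geq3$ and $s\in(0,1)$, the set $E\times\R^{d-3}$ is an entire minimiser for some kernel of the form \eqref{eq:K} in $\R^d$. Its singular set contains $\{0\}\times\R^{d-3}$.
\end{cor}
\begin{proof}
Let $d>3$, and let $\zeta\in C_c^\infty(\R^{d-3})$ be even and nonnegative, with integral $1$. For $(h,h'')\in\R^3\times\R^{d-3}$ and a small $\eps'>0$, put
\[\tilde K(h,h'')\eqdef\eps'|(h,h'')|^{-d-s}+\big(K(h)-c\eps'|h|^{-3-s}\big)|h|^{3-d}\zeta(h''/|h|),\]
where $c$ is such that $\int\tilde K\de h''=K$. This kernel has the form \eqref{eq:K}. By submodularity, it suffices to consider a one-sided variation $A$ of the cylinder. Let $v(x)$ be the measure of the fibre of $A$ over $x\in\R^3$. Then
\[\Per_{\tilde K}(A)\geq\frac12\iint K(x-y)|v(x)-v(y)|\de x\de y=\int_0^\infty\Per_K(\{v>t\})\de t.\]
The other term in the cost is linear in $v$. So the cost of $A$ is at least $\int_0^\infty D(E;\{v>t\})\de t\geq0$.
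\end{proof}

\subsection{Smoothing of the kernel and barriers}
Let $\sigma_f^r$ be the convolution of $\sigma_f$, within the plane $\{z=1\}$, with a standard radial mollifier supported in a disc of radius $r$. Its density is at least $cr^{-2}$ within distance $r/2$ of each $\theta_m$. We put $\sigma_f^0\eqdef\sigma_f$ and
\[
\sigma_{\lambda,\eps}\eqdef(1-\mu)\sigma_f^\eps+\mu\sigma_f^\lambda+\sigma_a+\eps\,\mathscr H^2\llcorner\mathbb S^2,\qquad0\leq\eps\leq\lambda.
\]
If $\eps>0$, this measure corresponds to a kernel of the form \eqref{eq:K}. The first summand will confine the surface to a layer much thinner than $\lambda$, and inside this layer the second one will make it very stiff.

Smoothing blunts the edges, so we introduce an inner barrier
\[
P_\lambda\eqdef\epi(N+\lambda b),\qquad b\eqdef\omega^{-1}(|\xi|-1+\omega)_+^2\,N .
\]
Here $0\leq b\leq\omega N$, and $b$ is convex on each sector. Thus $P_\lambda$ is a convex cone for small $\lambda$. Given a chord $J$, we denote by $J'$ the part of it on which $b=0$. We write $\mathrm{d}J$ for the measure on the chords of all families for which $\mathrm{d}J\de t=\mathrm{d}x'$ in each family. Finally, let
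\[\mathscr F\eqdef\{f\text{ symmetric}:|f-f_0|\leq\tfrac\eta8N^{-s}\}.\]

\begin{prop}[Barriers]\label{stm:barrier}
Let $\omega$, then $\mu$, then $\lambda$ be small enough. Let $\sigma=\sigma_{\lambda,0}$ and $f\in\mathscr F$, and let $\psi\geq0$ be bounded with compact support in $\R^2$. Put $A^+=\{N-\psi<z<N\}$ and $A^-=\{0<z-N-\lambda b<\psi\}$. Then
\begin{align*}
D_\sigma(P;A^+)-\int f\psi&\geq\frac\eta8\int\frac\psi{N^s}+\frac{c_*}4\int\Big(\min_{\kappa}\int_J|\psi-\kappa|\Big)\frac{\mathrm{d}J}{|J|^s},\\
D_\sigma(P_\lambda;A^-)+\int f\psi&\geq\frac\eta8\int\frac\psi{N^s}+\frac{c_*}4\int\Big(\min_{\kappa}\int_{J'}|\psi-\kappa|+\int_{J\setminus J'}\psi\Big)\frac{\mathrm{d}J}{|J|^s}.
\end{align*}
\end{prop}
\begin{proof}
Lines with directions in the support of $\sigma_a$ meet both cones in half-lines, so we may discard them.

In the first inequality we may also discard $\sigma_f^\lambda$, because $P$ is convex. For $\sigma_f$ we apply Lemma \ref{stm:line} with $v=u$ and $g_m^+$. The volume term comes from \eqref{eq:g+} and \eqref{eq:f0}, if $\mu$ is small. The last term comes from \eqref{eq:strict}, integrated over the lines that lie above the same chord, since
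\[\int_0^\infty\min\{|J\cap\{\psi>h\}|,|J\cap\{\psi\leq h\}|\}\de h=\min_\kappa\int_J|\psi-\kappa|.\]

For the second inequality we take $v=u-\lambda b$ and $H=H_0-\eta$. We start with $\sigma_f$, and $o(1)$ refers to $\omega,\lambda\to0$. The maximum set of $v$ lies above $J'$. There we use $g_m$ plus the constant that makes the integral equal to $\varpi(|J'|)$. This constant is $o(1)|J|^{-s}$, and \eqref{eq:strict} holds on $J'$ by \eqref{eq:open}.

The interval $\{v\geq v(x)\}$ contains this maximum set and also $\{u\geq u(x)+\lambda N\}$. Off the chord, the slope of $u$ is bounded away from $0$. Hence either $\rho_m\leq|J|+C\lambda N$, or the second set has length at least $\rho_m-C\lambda N$. In both cases $|\{v\geq v(x)\}|\geq(1-o(1))\rho_m$. By \eqref{eq:lower}, the density given by Lemma \ref{stm:line} is at most
\[g_m+o(1)N^{-s}-c_*|J|^{-s}\chi_{J\setminus J'}.\]
Since $f\geq(H_0-\eta/4)N^{-s}$, the inequality follows for small $\mu$, provided that
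\begin{equation}\label{eq:soft}
D_{\sigma_f^\lambda}(P_\lambda;A^-)\geq-C\int\psi N^{-s},\qquad\text{with $C$ independent of $\lambda$ and $\mu$}.
\end{equation}

To prove \eqref{eq:soft}, let $|\theta-\theta_m|\leq\lambda$. Above $S_i$, the slope of $v$ in the direction $\theta$ is $\ell_i(\theta)-\lambda\nabla b\cdot\theta'$. If $i\neq m\pm k$, it has the sign of $\ell_i(\theta_m)$. If $i=m\pm k$, then $|\ell_i(\theta)|\leq\lambda$, whereas $|\nabla b\cdot\theta'|>1$ on $\{|\xi|>1-\omega/2\}$, by \eqref{eq:chord}. So $v$ attains its maximum along the line above $S_{m\pm k}\cap\{|\xi|\leq1-\omega/2\}$. Within a sector $|v''|\leq C\lambda/N$. The distance from $x$ to the maximum set is therefore at least $cN\min\{1,|\nabla v(x)\cdot\theta|/\lambda\}$, and so is $|\{v>v(x)\}|$. The function $\theta'\mapsto\nabla v(x)\cdot\theta$ is affine, with gradient of length at least $1/2$. As $s<1$, we get $\int|\{v>v(x)\}|^{-s}\de\sigma_f^\lambda\leq CN^{-s}$, which gives \eqref{eq:soft}.
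\end{proof}

\subsection{Estimates at all scales: the construction of a stationary set}
Let $\eps>0$ and let $K$ be the kernel of $\sigma_{\lambda,\eps}$. We first study a single sheet, on which the other one acts through a given force $f\in\mathscr F$. As in \cite{CL}, the perimeter of an epigraph is a convex functional. Indeed, for $h\in\R^2$ put
\[\Psi_h(t)\eqdef\int_\R K(h,\zeta)|\zeta-t|\de\zeta,\qquad\text{so that}\quad\Psi_h''(t)=2K(h,t),\quad|\Psi_h'|\leq C|h|^{-2-s}.\]
We write $\Delta w\eqdef w(x')-w(y')$ and $\Psi=\Psi_{x'-y'}$, and we minimise
\[
\frac12\iint\big[\Psi(\Delta w)-\Psi(\Delta N)\big]\de x'\de y'+\int f\,(w-N)\qquad\text{subject to }|w-N|\leq\chi_{\{N<1\}}.
\]
This functional is strictly convex and it controls the $W^{s,1}$-seminorm of $w-N$. It thus has a unique minimiser $w_f$, which is symmetric.

The set $\epi w_f$ also minimises $\Per_K(F)-\int_Ff$, in the sense of energy differences, among all the sets $F$ that lie between the two obstacles. To see this, replace $F$ by the epigraph of $w=N+\int(\chi_P-\chi_F)\de z$. The volume term does not change, and for all $x',y',\zeta$,
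\[\int|\chi_F(x',z)-\chi_F(y',z-\zeta)|\de z\geq|\Delta w-\zeta|.\]
In particular, if a ball $B$ lies between the obstacles, then $F=\epi w_f$ and its complement satisfy
\begin{equation}\label{eq:ball}
\Per_K(F\cap B)\leq2L_K(F\cap B,B^\co)+\int_{F\cap B}f.
\end{equation}

Next, we compare a function $w=N+\phi$ with the translates of the barriers. For $\kappa\in\R$ put
\[
\beta^+\eqdef N+\kappa,\quad\beta^-\eqdef N+\lambda b+\kappa,\quad\psi^+\eqdef(\beta^+-w)_+,\quad\psi^-\eqdef(w-\beta^-)_+ .
\]
Let $A^\pm$ be the region between the graphs of $\beta^\pm$ and of $\beta^\pm\mp\psi^\pm$. Let $A^\pm_{R,\Lambda}$ be the part of it where $N<R$ and $|z-\beta^\pm|<\Lambda$. If $w=w_f$, and $\beta^\pm$ lies between the obstacles on $\{N<R\}$, then
\begin{equation}\label{eq:compare}
D_\sigma(\epi\beta^\pm;A^\pm_{R,\Lambda})\mp\int_{A^\pm_{R,\Lambda}}f\leq2L_\sigma\big(A^\pm_{R,\Lambda},A^\pm\cap\{N>R\}\big)
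\end{equation}
with $\sigma=\sigma_{\lambda,\eps}$. We check this for $\beta=\beta^+$, the other case being symmetric. We use the competitor $w+\psi$, where $\psi=\min\{\psi^+,\Lambda\}\chi_{\{N<R\}}$, and we need an upper bound for
\[\Psi(\Delta w+\Delta\psi)+\Psi(\Delta\beta-\Delta\psi)-\Psi(\Delta w)-\Psi(\Delta\beta).\]
If $x'$ and $y'$ are on the same side of $\{N=R\}$, then $\Delta\psi$ lies between $0$ and $\Delta\beta-\Delta w$, so this quantity is nonpositive. If $\psi(x')>0$ and $N(y')>R$, then $\Delta w+\psi(x')\leq\Delta\beta+\psi^+(y')$, and the quantity is at most $\int_0^{\psi(x')}\int_0^{\psi^+(y')}\Psi''(\Delta\beta-t+t')\de t'\de t$. Integrating in $x'$ and $y'$ gives \eqref{eq:compare}.

The key step is a Liouville property of these inequalities. It rests on the fact that $N$ is almost constant along a chord.

\begin{lemma}[Saint-Venant estimate]\label{stm:SV}
Let $\phi\colon\R^2\to[-\infty,+\infty]$ be symmetric, with $|\phi|\leq\lambda N$ on $\{N\geq1\}$. Suppose that \eqref{eq:compare} holds for all $\kappa$, $R$, $\Lambda$, with $\sigma=\sigma_{\lambda,0}$ and some $f\in\mathscr F$. If $k$ is large, depending only on $s$, and $\omega$, $\lambda$ are small, then $\kappa\leq\phi\leq\kappa+\lambda b$ for some $\kappa\in\R$.
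\end{lemma}
\begin{proof}
Put $\psi_\kappa\eqdef\psi^++\psi^-=\dist(\phi-\kappa,[0,\lambda b])$. Let $R$ be large, let $|\kappa|\leq2\lambda R$, and let $\mathscr S\eqdef\{|N-R|<4\gamma R\}$.

\emph{Step 1: the interaction across the cut.} We average \eqref{eq:compare} over the radii $R'\in(R,(1+\gamma)R)$. Consider $x\in A^\pm$ with $N(x')<(1+\gamma)R$, and $y=x+t\theta\in A^\pm$ with $N(y')>R$. The proportion of radii that separate them is at most $\min\{1,2|t|/(\gamma R)\}$. Moreover, $|u(y)|\leq4\lambda N(y')$.

Along the line, $u$ is concave. Its slope is bounded away from $0$, unless $|\theta-\theta_m|\leq\lambda$ and $y'\in S_{m\pm k}$. Apart from this exceptional case, the admissible values of $t$ lie in two intervals, each of length at most $C\lambda(R+\min|t|)$. Their contribution to $\int|t|^{-1-s}\min\{1,2|t|/(\gamma R)\}\de t$ is at most $C\lambda^{1-s}R^{-s}$.

In the exceptional case, the projected line crosses $S_i$, $i=m\pm k$, transversally at $y'$. Hence $N(x')\geq cN(y')\geq1$ and $|t|\leq CR$. It follows that $u(x)$ and $\ell_i(x)=u(y)-t\ell_i(\theta)$ are both $O(\lambda R)$, so $x'$ is within $C\lambda R$ of $S_i$. For a given $x$ and small $\lambda$, this leaves at most four values of $m$. It also forces $x'\in\mathscr S$, by \eqref{eq:chord}. Each of these $m$ carries mass $1$, and it contributes at most $C_s(\gamma R)^{-s}$.

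We bound the left-hand side of \eqref{eq:compare} by Proposition \ref{stm:barrier}, and we absorb the terms with $\lambda^{1-s}$. Then we let $\Lambda\to\infty$. The outcome is
\begin{equation}\label{eq:cacc}
\frac\eta{16}\int_{\{N<R\}}\frac{\psi_\kappa}{N^s}+\frac{c_*}4\int_{J\subset\{N<R\}}X_\kappa(J)\frac{\mathrm{d}J}{|J|^s}\leq\frac{C_s}{(\gamma R)^s}\int_{\mathscr S}\psi_\kappa,
\end{equation}
where
\[X_\kappa(J)\eqdef\int_J|\psi^+-h^+|+\int_{J'}|\psi^--h^-|+\int_{J\setminus J'}\psi^-\]
and $h^+$, $h^-$ are medians of $\psi^+$ on $J$ and of $\psi^-$ on $J'$. In particular, $\phi$ is locally integrable.

\emph{Step 2: an energy that does not depend on $\kappa$.} Put
\[e(J)\eqdef\min_{\kappa'}\int_J\psi_{\kappa'},\qquad\mathcal E(R)\eqdef\int_{J\subset\{N<R\}}e(J)\frac{\mathrm{d}J}{|J|^s}.\]
We test $e(J)$ with $\kappa'=\kappa-h^++h^-$. On $J'$ we have $\phi-\kappa=\psi^--\psi^+$, while on $J\setminus J'$ we use $\psi_{\kappa'}\leq\psi_\kappa+h^++h^-$. Since $|J\setminus J'|\leq2\omega|J|$ and $h^\pm|J|\leq4\int_J\psi_\kappa$, we get $e(J)\leq2X_\kappa(J)+32\omega\int_J\psi_\kappa$. For small $\omega$, the first term of \eqref{eq:cacc} absorbs the error. Hence
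\begin{equation}\label{eq:cacc2}
\mathcal E(R)\leq C_s(\gamma R)^{-s}\int_{\mathscr S}\psi_\kappa .
\end{equation}

\emph{Step 3: the choice of $\kappa$.} On $S_0$ we use the linear coordinates $p=N(1-\gamma\xi)$ and $q=N(1+\gamma\xi)$. The chords are the segments on which $p$ or $q$ is constant. Let $\kappa(p)$ realise $e$ on the chord labelled by $p$. For $p$ near $R$ we may take $|\kappa(p)|\leq2\lambda R$. By symmetry, the same function serves for the chords labelled by $q$ and for the other sectors.

If $p$ and $q$ are near $R$ and $|p-q|<\gamma R/2$, then $b=0$ at the point $(p,q)$. At this point,
\[|\kappa(p)-\kappa(q)|\leq\psi_{\kappa(p)}+\psi_{\kappa(q)}.\]
On $\mathscr S$, the variable $p$ ranges in an interval of length at most $12\gamma R$. We integrate the last inequality and we chain it a bounded number of times. If $\kappa$ is the mean of $\kappa(p)$ on that interval, then $\psi_\kappa\leq\psi_{\kappa(p)}+|\kappa(p)-\kappa|$ yields
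\begin{equation}\label{eq:poinc}
\int_{\mathscr S}\psi_\kappa\leq C_0\int_{J\subset\{|N-R|<C_0\gamma R\}}e(J)\de J
\end{equation}
with an absolute constant $C_0$.

\emph{Step 4: conclusion.} The chords in \eqref{eq:poinc} have length comparable to $\gamma R$. So \eqref{eq:cacc2} gives $\mathcal E(R)\leq C_s[\mathcal E((1+C_0\gamma)R)-\mathcal E((1-C_0\gamma)R)]$, and then
\[\mathcal E((1+C_0\gamma)R)\geq(1+c_s)\,\mathcal E((1-C_0\gamma)R)\qquad\text{for all large }R.\]
Unless it vanishes identically, $\mathcal E$ therefore grows at least like $R^{c_sk}$. On the other hand, \eqref{eq:cacc2} with $\kappa=0$ gives $\mathcal E(R)\leq CR^{3-s}$. If $k$ is large, we conclude that $\mathcal E\equiv0$. By \eqref{eq:poinc} and \eqref{eq:cacc}, for each large $R$ some $\psi_\kappa$ vanishes on $\{N<R\}$. Here $\kappa$ is the value of $\phi$ on $\{b=0\}$, so it does not depend on $R$.
\end{proof}

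\begin{prop}[Confinement]\label{stm:confine}
There is an absolute constant $C_1$ with the following property. If $\lambda$ is small and $\eps>0$ is small enough, then for every $f\in\mathscr F$ there is $\kappa_f$, with $|\kappa_f|\leq C_1\omega\lambda$, such that
\[|w_f-N-\kappa_f|\leq C_1\omega\lambda N\qquad\text{on }\{N<1/2\}.\]
\end{prop}
\begin{proof}
Let $\eps_j\to0$ and $f_j\in\mathscr F$, and let $\phi_j=w_{f_j}-N$. We shall use the weak-$*$ compactness of $N^s\mathscr F$ in $L^\infty$.

First we apply \eqref{eq:compare} with $\kappa=0$, $R=1$ and $\Lambda=2$, so that the right-hand side vanishes. The sets $A^\pm$ then have bounded perimeters. By Lemma \ref{stm:basic} and Proposition \ref{stm:barrier}, their limits are negligible. Now \eqref{eq:ball} and Lemma \ref{stm:basic}\ref{it:dens} show that
\begin{equation}\label{eq:unif}
\dist(\phi_j,[0,\lambda b])\to0\quad\text{locally uniformly in }\{0<N<1\}.
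\end{equation}

Call $r\leq1/2$ \emph{good} for $\phi_j$ if the essential oscillation of $\phi_j$ on $\{r/2<N<r\}$ is at most $2\omega\lambda r$. If all radii are good, the statement follows from \eqref{eq:unif} by summing over overlapping annuli, and this determines $C_1$. We may assume that $C_1\omega\leq1$.

Suppose instead that bad radii exist for infinitely many $j$. Choose a bad $r_j$ such that all the radii in $[2r_j,1/2]$ are good. By \eqref{eq:unif}, $r_j\to0$. Let $\kappa_j$ be the mean of $\phi_j$ on $\{r_j<N<2r_j\}$, and put $\tilde\phi_j\eqdef(\phi_j(r_j\,\cdot)-\kappa_j)/r_j$. The same summation gives $|\kappa_j|\leq\lambda$ and $|\tilde\phi_j|\leq\lambda N$ on $\{1<N<1/(2r_j)\}$.

After this rescaling the forces are still in $\mathscr F$, and the obstacles recede to infinity. By \eqref{eq:ball} and Lemma \ref{stm:basic}, a subsequence of the epigraphs converges in $L^1_{\rm loc}$ to $\epi(N+\phi)$, where $\phi$ may take infinite values. The inequalities \eqref{eq:compare} pass to the limit by Lemma \ref{stm:basic}\ref{it:lim}, because in each interaction the two sets are separated by a fixed Lipschitz surface. Lemma \ref{stm:SV} gives $\kappa\leq\phi\leq\kappa+\omega\lambda N$. By Lemma \ref{stm:basic}\ref{it:dens}, the oscillation of $\tilde\phi_j$ on $\{1/2<N<1\}$ is then at most $\omega\lambda+o(1)$. So $r_j$ is good for large $j$, a contradiction.
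\end{proof}

We can now let the force be produced by the other sheet. For an even function $w$, put
\[U_w(x)\eqdef2\int_{-\epi w}K(x-y)\de y.\]
Fix $\delta_0>0$ with $(1-2\delta_0)(1+\tau)>1$. If $x$ and $-y$ belong to the convex cone $\{z>(1-\delta_0)N\}$, so does $x-y$, and $|x-y|\geq c(|x|+|y|)$. For small $\lambda$, the smoothed atoms do not charge this cone. Hence, uniformly in $\lambda$ and $\eps$,
\begin{equation}\label{eq:far}
K(x-y)\leq C(|x|+|y|)^{-3-s},\qquad|\nabla U_w(x)|\leq C|x|^{-1-s}
\end{equation}
for such $x$ and $y$, provided that $|w-N|\leq\lambda N$. For the same reason,
\begin{equation}\label{eq:force}
|U_w(x',w(x'))-f_0(x')|\leq C\lambda N^{-s}.
\end{equation}

\begin{prop}[Existence of a stationary set]\label{stm:stat}
If $\lambda$ is small and $\eps>0$ is small enough, there is a symmetric $w$ with $|w-N|\leq C_1\omega\lambda N$ on $\R^2$, whose epigraph has locally finite $K$-perimeter, and such that
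\begin{equation}\label{eq:EL}
\frac12\iint\Psi'(\Delta w)\Delta\psi\de x'\de y'+\int U_w(x',w(x'))\psi(x')\de x'=0
\end{equation}
for every bounded $\psi\in W^{s,1}(\R^2)$ with compact support.
\end{prop}
\begin{proof}
For $f\in\mathscr F$, let $\hat w$ be equal to $w_f-\kappa_f$ on $\{N<1/2\}$ and to $N$ elsewhere. Put $\Phi(f)\eqdef U_{\hat w}(\,\cdot\,,\hat w)$. By \eqref{eq:force}, $\Phi$ maps $\mathscr F$ into itself.

If $N^sf_j\to N^sf$ weakly-$*$, then $w_{f_j}\to w_f$ in $L^1_{\rm loc}$, by compactness and uniqueness. Proposition \ref{stm:confine} then gives $\kappa_{f_j}\to\kappa_f$. So $\Phi$ is weakly-$*$ continuous, and the Schauder--Tychonoff Theorem provides a fixed point $f$.

The obstacles are not touched on $\{N<1/2\}$. There, $w_f$ satisfies the Euler--Lagrange equation with force $U_{\hat w}(\,\cdot\,,\hat w)$. By \eqref{eq:ball}, along some sequence $r\to0$ the functions $(w_f(r\,\cdot)-\kappa_f)/r$ converge a.e.\ to a function $w$ whose epigraph has locally finite perimeter. The functions $\hat w(r\,\cdot)/r$ have the same limit. The equation passes to the limit by dominated convergence.
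\end{proof}

\subsection{A Hardy inequality: the proof of minimality}
For each small $\lambda$ we fix $\eps$ and $w$ as in Proposition \ref{stm:stat}, and we put
\[E_+\eqdef\epi w,\qquad E_\lambda\eqdef E_+\cup(-E_+),\qquad f\eqdef U_w(\,\cdot\,,w),\qquad v(x)\eqdef\big||z|-w(x')\big|.\]
In this subsection, constants do not depend on $\lambda$ and $\eps$.

\begin{lemma}\label{stm:hardy}
Let $A\subset\{z>0\}$ be a one-sided variation of $E_+$. Then, with the upper sign if $A\subset E_+^\co$ and the lower one otherwise,
\[\mathcal X\eqdef D(E_+;A)\mp\int_Af\geq c\int_A\min\Big\{\frac v{\lambda N},1\Big\}N^{-s}.\]
\end{lemma}
\begin{proof}
We may assume that $\Per_K(A)$ is finite. Let $F=E_+\triangle A$. As in \cite{Cab}, we calibrate with the vertical translates of $E_+$. Let $\zeta(x,y)$ be the sign of $x_3-y_3-\Delta w$. For $G=E_+$ we have $|\chi_G(x)-\chi_G(y)|=\zeta(x,y)(\chi_G(x)-\chi_G(y))$. For $G=F$ the same holds, except on the pairs that $F$ puts in the wrong order, where the two sides differ by $2$.

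The integral of $K(x-y)\zeta(x,y)$ in either vertical variable is $-\Psi'(\Delta w)$. We can thus apply \eqref{eq:EL} with $\psi=\int(\chi_{E_+}-\chi_F)\de z$, and we obtain
\begin{equation}\label{eq:excess}
\mathcal X=2\int_A\int_{Y(x)}K(x-y)\de y\de x.
\end{equation}
Here $Y(x)$ consists of the points $y\notin A$ that lie on the same side of the graph of $w$ as $x$, and at a smaller vertical distance from it.

It suffices to estimate the part of $A$ above $S_0$. Let $e$ range over the vectors of length $|\theta_k'|$ with $|e-\theta_k'|<\lambda/8$, and let $\bar e$ be the mirror image of $e$ in the axis of $S_0$. We say that $x',y'\in S_0$ are \emph{linked} if they lie on a section of $S_0$ parallel to some $e$ or $\bar e$, at a distance of at least one tenth of its length.

Let $y'=x'+te$ be linked to $x'$, so that $|t|\geq\gamma N/10$, and put $h\eqdef\omega\lambda N(x')$. Let $x$ and $y$ lie over $x'$ and $y'$, on the same side of the graph, at vertical distances from it that differ by less than $h$. Then $y_3-x_3=t\nu_0\cdot e+O(\omega\lambda N)$, with an absolute constant. We may assume that $\omega/\gamma$ is small. The direction of $y-x$ is then within $\lambda/2$ of $\theta_k$, and \eqref{eq:density} gives $K(x-y)\geq c\lambda^{-2}N^{-3-s}$. The same holds for $\bar e$.

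Let $A_{x'}\subset(0,\infty)$ be the set of the values of $v$ on the fibre of $A$ over $x'$. Put $\phi(x')\eqdef|A_{x'}|$ and
\[Q(x',y')\eqdef\frac1h\int_0^h\big|\{t\in A_{x'}:t>t',\ t-t'\notin A_{y'}\}\big|\de t'.\]
The directions $e$ fill an angle comparable to $\lambda$. Using polar coordinates for $y'$ in \eqref{eq:excess}, we find one $e$ such that
\begin{equation}\label{eq:Q}
\int_{S_0}N^{-1-s}\int Q(x',y')\de\mathscr H^1(y')\de x'\leq C\mathcal X,
\end{equation}
where $y'$ ranges over the points linked to $x'$ through $e$ or $\bar e$.

Let $\Theta(t)\eqdef\min\{t^2/(\lambda N(x')),|t|\}$. The integrand in the definition of $Q$ is at least $\phi(x')-\phi(y')-t'$. Also, if the condition $t-t'\notin A_{y'}$ is dropped, then $Q$ increases by at most $\phi(x')\min\{\phi(y')/h,1\}$. Hence, for linked points,
\begin{gather}
\Theta(\phi(x')-\phi(y'))\leq C\big(Q(x',y')+Q(y',x')\big),\label{eq:Q1}\\
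\int_{A_{x'}}\min\{t/h,1\}\de t\leq Q(x',y')+C\Theta(\phi(x'))+C\Theta(\phi(y')).\label{eq:Q2}
\end{gather}

Choose linear coordinates $p$, $q$ that vanish on $e$ and $\bar e$ respectively, in which $S_0=\{\varrho^{-1}<p/q<\varrho\}$. Here $\varrho$ is close to $(1+\gamma)/(1-\gamma)$. We can pass from $(p,q)$ to $(\varrho p,\varrho q)$ by two moves within $S_0$, one parallel to $e$ and one to $\bar e$: first multiply the smaller coordinate by $\varrho$, then the other one. We split each move by inserting a third point of the same section, linked to both ends, and we average over this point. Then \eqref{eq:Q} and \eqref{eq:Q1} give
\[\|\phi-\phi(\varrho\,\cdot)\|^2\leq C\mathcal X,\qquad\text{where }\|\phi\|^2\eqdef\int_{S_0}\Theta(\phi)N^{-s}\de x'.\]
Since $\sqrt\Theta$ is subadditive, $\|\cdot\|$ satisfies the triangle inequality. A change of variables shows that $\|\phi(\varrho\,\cdot)\|^2\leq\varrho^{s-1}\|\phi\|^2$. As $\varrho^{s-1}<1$ and $\|\phi\|$ is finite, we deduce that $\|\phi\|^2\leq C\mathcal X$. Integrating \eqref{eq:Q2} concludes the proof.
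\end{proof}

\begin{prop}[Minimality in a conical neighbourhood]\label{stm:local}
There is $\delta>0$ such that, for all small $\lambda$, every one-sided variation $A$ of $E_\lambda$ contained in $\Gamma\eqdef\{||z|-N|<\delta N\}$ satisfies
\[D(E_\lambda;A)\geq c\int_A\min\Big\{\frac v{\lambda N},1\Big\}N^{-s}.\]
\end{prop}
\begin{proof}
Let $\lambda\leq\delta\leq\delta_0$, and write $A=A_1\cup(-A_2)$ with $A_i\subset\{z>0\}$. With the signs of Lemma \ref{stm:hardy},
\[D(E_\lambda;A)=\sum_{i=1,2}\Big(D(E_+;A_i)\mp\int_{A_i}U_w\Big)-2L_K(A_1,-A_2).\]
By \eqref{eq:far}, $|U_w-f|\leq CvN^{-1-s}$ on $A_i$. Let $\phi_i(x')$ be the length of the fibre of $A_i$. The integral of $v$ on this fibre is at least $\phi_i^2/2$, so
\[L_K(A_1,-A_2)\leq C\iint\frac{\phi_1(x')^2+\phi_2(y')^2}{(|x'|+|y'|)^{3+s}}\de x'\de y'\leq C\int_AvN^{-1-s}.\]
On $\Gamma$ we have $v/N\leq2\delta\min\{v/(\lambda N),1\}$. For small $\delta$, Lemma \ref{stm:hardy} therefore absorbs both errors.
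\end{proof}

The aperture $\delta$ does not depend on $\lambda$. This allows us to exclude the remaining competitors by means of the crystalline problem.

\begin{proof}[Proof of Theorem \ref{stm:main}]
We claim that $E=E_\lambda$ has the minimality properties in the statement when $\lambda$ is small. The other assertions then follow from $|w-N|\leq\lambda N$.

Suppose that the claim fails along a sequence $\lambda_j\to0$, and write $E_j$ and $\sigma_j$ for the corresponding sets and measures. Notice that $\sigma_j\rightharpoonup\sigma_0$. By the existence theorem of \cite{BP}, in some ball there is a minimiser $F_j\neq E_j$ with exterior datum $E_j$. We assume that $A_j\eqdef F_j\setminus E_j$ is not negligible for infinitely many $j$. Otherwise the same argument applies to the complements. For any $X\subset A_j$, the set $F_j\setminus X$ is a competitor, and hence
\begin{equation}\label{eq:remove}
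\Per_{\sigma_j}(X)\leq2L_{\sigma_j}(X,F_j\setminus X),\qquad\text{so that}\quad D_{\sigma_j}(E_j;X)\leq2L_{\sigma_j}(X,A_j\setminus X).
\end{equation}

Taking $X=A_j$, we see from Proposition \ref{stm:local} that $A_j\setminus\Gamma$ is not negligible. The properties of $E_j$ are invariant under dilations. We may thus assume that $A_j\setminus\Gamma\subset B_1$, and that this set has a density point $x_j$ with $|x_j|\geq1/2$. A ball of fixed radius centred at $x_j$ misses $E_j$. So \eqref{eq:remove} and Lemma \ref{stm:basic}\ref{it:dens} give $|A_j\cap B_2|\geq c$. Taking instead $X=A_j\setminus B_1\subset\Gamma$, we get
\begin{equation}\label{eq:tail}
c\int_{A_j\setminus B_1}\min\Big\{\frac v{\lambda_jN},1\Big\}N^{-s}\leq2\Per_{\sigma_j}(B_1)\leq C.
\end{equation}

Let $E_j^*\eqdef\{|z|>(1-\lambda_j)N\}\supset E_j$ and $A_j^*\eqdef F_j\setminus E_j^*\subset A_j$. By the first inequality in \eqref{eq:remove}, for every $R$,
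\[D_{\sigma_j}(E_j^*;A_j^*\cap B_R)\leq2L_{\sigma_j}(A_j^*\cap B_R,A_j^*\setminus B_R).\]
In particular, the sets $A_j^*\cap B_R$ have bounded perimeters. By Lemma \ref{stm:basic}, a subsequence of $A_j^*$ converges in $L^1_{\rm loc}$ to a set $A\subset E_0^\co$, and the inequality passes to the limit. The sets $A_j$ have the same limit. Hence $|A|>0$, and $\int_A|x|^{-s}$ is finite by \eqref{eq:tail} and Fatou's Lemma. Theorem \ref{stm:cryst} now yields
\[c\int_{A\cap B_R}|x|^{-s}\leq2L_{\sigma_0}(A\cap B_R,B_R^\co)\leq C\int_{A\cap B_R}(R-|x|)^{-s}.\]
Averaging over $R\in(r,2r)$, we find $\int_{A\cap B_r}|x|^{-s}\leq Cr^{-s}|A\cap B_{2r}|$. By dominated convergence, the right-hand side tends to $0$ as $r\to\infty$. So $A$ is negligible, a contradiction.
\end{proof}

\begin{oss}[Outlook]
The minimiser of Theorem \ref{stm:main} is trapped between two nearby cones, and so are all its blow-ups and blow-downs. We have not shown that it can be taken to be an exact cone, nor that the origin is its only singular point. The monotonicity formula of \cite{CRS}, which would settle the first question, is specific to the isotropic kernel.

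The function $a$ that we construct is far from constant. It would be interesting to know how much anisotropy a singularity in $\R^3$ requires, and in particular whether one can occur when $K$ is a power of a norm, as in \cite{Lud}.
\end{oss}

\end{document}
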